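\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}_\eta}
\newcommand{\supp}{\operatorname{supp}}

\title[Loss of energy for supercritical wave systems]
{Finite time loss of energy for defocusing energy supercritical wave systems}
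\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that energy conserving solutions of a defocusing, energy supercritical wave system need not exist, even for smooth compactly supported data. For every $d\ge3$ and every $p>1+\frac4{d-2}$ we construct a smooth potential $F$ on $\R^m$, positive away from the origin and homogeneous of degree $p+1$ outside the unit ball, for which smooth solutions of $u_{tt}-\Delta u=-\nabla F(u)$ concentrate an arbitrarily large fraction of their energy at one point in finite time. No weak solution with the same data conserves energy, and none that obeys the energy inequality is continuous in the energy space. Data with these two properties are dense in the energy space. The number $m$ of components is large, and the scalar case is left open.
\end{abstract}

\maketitle

\section{Introduction}

We study the initial value problem for the defocusing wave system
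\begin{align*}
(\mathrm{NLW})\qquad
\left\{\begin{array}{l}
u_{tt}-\Delta u=-\nabla F(u),\\
u(0,x)=u_0(x),\quad \partial_tu(0,x)=u_1(x),
\end{array}\right.
\end{align*}
where $u:\R\times\R^d\to\R^m$ and $d\ge3$. Following Tao \cite{Tao}, we call $F\in C^\infty(\R^m)$ a \emph{defocusing potential of order $p+1$} if $F(0)=0$, $F>0$ away from the origin, and $F(\lambda y)=\lambda^{p+1}F(y)$ whenever $\lambda\ge1$ and $|y|\ge1$. The model is $F(y)=|y|^{p+1}/(p+1)$ with $p$ odd.

Smooth compactly supported solutions conserve the energy
\begin{equation*}
E(u[t])=\int_{\R^d}e[u](t,x)\,dx,\qquad
e[u]=\tfrac12|u_t|^2+\tfrac12|\nabla u|^2+F(u),
\end{equation*}
where $u[t]=(u(t),u_t(t))$. For homogeneous $F$ the equation is invariant under
\begin{equation}\label{scaling}
u\mapsto\lambda^{\frac2{p-1}}u(\lambda t,\lambda x),
\end{equation}
which multiplies the energy by $\lambda^{\frac4{p-1}-(d-2)}$. The problem is thus energy critical for $p=1+\frac4{d-2}$, and energy supercritical for larger $p$.

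Up to the critical power, the energy space is a phase space for the scalar equation. Global regularity in dimension three goes back to J\"orgens \cite{Jor}, Struwe \cite{St88} and Grillakis \cite{Gri}. Shatah and Struwe \cite{SS} showed that at the critical power all finite energy data launch global solutions which are continuous in the energy space and conserve energy. Planchon \cite{Pla} in dimensions $4$ and $5$, and Bulut, Czubak, Li, Pavlovi\'c and Zhang \cite{BCLPZ} in higher dimensions, proved that continuity in the energy space by itself determines the solution. The paper \cite{BCLPZ} also gives, for $d\ge6$, the stability theory on which the method of Kenig and Merle \cite{KM} relies.

It is an old question how much of this survives at supercritical powers. Segal \cite{Seg}, Lions \cite{Lio} and Strauss \cite{Str} constructed global weak solutions by compactness. These are only weakly continuous in time, and are only known to satisfy the inequality $E(u[t])\le E(u[0])$. Struwe \cite{St06} proved that they agree with the smooth solution as long as the latter exists. The ill-posedness results of \cite{Leb,CCT,IMM} exhibit loss of higher regularity and failure of uniform continuity of the flow. They do not decide whether there is always a solution that conserves energy.

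Smooth solutions are now known to blow up. Tao \cite{Tao} proved this for $d=3$ and every $p>5$, with a suitable defocusing potential on $\R^{40}$. For pure powers and certain pairs $(d,p)$ with $d\ge4$, blow-up was proved for complex valued solutions by Shao, Wei and Zhang \cite{SWZ1} and by Buckmaster and Chen \cite{BC}, building on \cite{MRRS}. Real valued examples were found very recently by Cadiot, Ionescu and Palasek \cite{CIP} and by Shao, Wei and Zhang \cite{SWZ2}. All these singularities are modelled on self-similar or discretely self-similar profiles, whose energy in the backward light cone tends to zero like a power of the remaining time. They are therefore compatible with a global energy conserving flow on the energy space.

Our aim is to show that, in Tao's class of potentials, such a flow can fail to exist at every supercritical power and in every dimension $d\ge3$. Specifically:
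\begin{enumerate}
\item We construct a defocusing potential and $C_c^\infty$ data whose solution is smooth except at one point $(T,0)$, and which sends all but an arbitrarily small part of its energy into that point. See Theorem \ref{thm_main}.
\item For these data the energy inequality is strict at time $T$, whichever weak solution obeying it is chosen. Data with no energy conserving solution on a given time interval, however short, are dense in the energy space (Corollary \ref{cor_dense}). Reversing time shows that unconditional uniqueness fails among solutions of bounded energy (Corollary \ref{cor_nonunique}).
\end{enumerate}
We know of no earlier example of a smooth solution of an unforced defocusing equation of this form that loses energy. Our potential satisfies $y\cdot\nabla F\ge(p+1)F$, so the Morawetz and conformal inequalities of the pure power equation hold for it. As in \cite{Tao}, the potential is designed for the purpose and $m$ is large. We do not settle the question for the scalar equation. The theorem does show that a proof of energy conservation there would have to use a property that systems do not share.

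The proof has three steps. Put the singular point at the origin, and let $\rho$ be the Euclidean distance to it in space-time.

We first construct a positive definite, trace free, divergence free tensor $\Theta$, which will be the main part of the stress-energy tensor. It describes a spherical shell that implodes at a speed tending to that of light, and that radiates a fraction $O(k^{-2})$ of its energy at the $k$-th dyadic scale. Since these losses are summable, a positive amount of energy reaches the origin.

Next we realize $\Theta$ by null plane waves of amplitude about $\rho^{-\beta}$ and frequency about $\rho^{\beta-d/2}$. Steering these waves takes a force of size about $\rho^{-d/2-1}$. A background of massive waves keeps $|u|$ of size $\rho^{-\beta}$, so that the nonlinearity has size $\rho^{-\beta p}$. The steering force is negligible in comparison if $\beta p>\frac d2+1$, and the background has finite energy if $\beta(p+1)<d$. These two conditions are compatible exactly when $p$ is supercritical. The waves pass their energy to higher frequencies through the exact resonances $\varphi^{k+2}=\varphi^{k+1}+\varphi^k$, where $\varphi$ is the golden ratio. Such resonances create additional conservation laws, coming from Galois conjugation, and we satisfy these by using the waves in pairs.

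Finally we read off the potential from the solution. The curve of directions $u/|u|$ is not periodic in $\log\rho$, so the smoothness of $F$ is not automatic. We obtain it because the steering force is smaller than the nonlinearity by a power of $\rho$, while each derivative of $F$ costs only $\rho^{-o(1)}$.

The strategy of choosing the stress-energy tensor first, then the field by an isometric embedding, and the potential last, is due to Tao \cite{Tao}, whose profile is also concentrated near the light cone. Rapid oscillation at an amplitude above the self-similar one appears in \cite{MRRS,SWZ1}. Sums of null dusts are realized by high frequency waves in general relativity \cite{HL,Tou}, and golden ratio frequencies are familiar from shell models of turbulence \cite{LPP}.

\subsection*{Organization of the paper}
Section \ref{sec-notation} fixes notation and contains two lemmas of Nash type. The results are stated in Section \ref{sec-results}. Section \ref{sec-tensor} constructs the tensors, and Section \ref{sec-singular} the singular solution and the potential. In Section \ref{sec-loss} we pass to compactly supported data and to weak solutions.

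\section{Notation and Preliminaries}\label{sec-notation}

\subsection{Notations}
We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Points of $\R^{1+d}$ are $z=(t,x)=(z^0,\dots,z^d)$, and
\[
\rho=|z|,\qquad \hat z=z/\rho,\qquad \tau=\log(1/\rho).
\]
The symbols $\partial$, $\partial^2$ and $\dv$ denote the Euclidean gradient, Hessian and divergence in $z$. With $\eta=\operatorname{diag}(-1,1,\dots,1)$ we have $\Box=\dv(\eta\,\partial)=-\partial_t^2+\Delta$, and the equation reads $\Box u=\nabla F(u)$. For a symmetric matrix field $P$ we put
\[
(\dv P)^\alpha=\sum_\gamma\partial_\gamma P^{\gamma\alpha},\qquad \tr P=\operatorname{tr}(\eta P),
\]
and call $P$ \emph{trace free} if $\tr P=0$. Inequalities between symmetric matrices are in the sense of quadratic forms. We identify $\C$ with $\R^2$, and a dot is always the real Euclidean product. The Gram matrix of a vector valued map $w$ is $G(w)=(\partial_aw\cdot\partial_bw)_{a,b}$.

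We fix $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$, $\chi>0$ on $[-\frac23,\frac23]$, and $\sum_{k\in\Z}\chi(\cdot-k)^2=1$.

\subsection{Function Spaces}
The energy space is $\cE=(H^1\cap L^{p+1})\times L^2$, consisting of $\R^m$-valued functions on $\R^d$. The energy is continuous on $\cE$. By $C_b^\infty$ we mean bounded smooth functions with all derivatives bounded.

The construction takes place in the cones
\[
\HH=\{z:\ t<\rho/2\},\qquad \HH_0=\{z\ne0:\ t\le0\}\subset\HH.
\]
A smooth function $f$ on an open subset of $\HH$ belongs to $S^s$ if $|\partial^\gamma f|\le C_\gamma\rho^{s-|\gamma|}$ for all multi-indices $\gamma$. It belongs to $S^s_{\log}$ if the same holds with an additional factor $(1+|\tau|)^{C_\gamma}$. A function on $\HH$ said to be \emph{homogeneous of degree $s$} is understood to lie in $S^s$.

\subsection{Decomposition of positive matrices}
A \emph{packet} on an open set $O$, with values in an abelian group $\Lambda$, is a pair $(b,\xi)$ such that $b\in C^\infty(O;\R)$ and $\xi$ is a locally constant map from a neighbourhood of $\supp b$ to $\Lambda$. Expressions such as $b^2\xi\otimes\xi$ are extended by zero. A locally finite family of packets with disjoint supports can be merged into one packet.

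We use two settings.
\begin{itemize}
\item[(A)] $\cN=\R^n$, and $\epsilon_1,\dots,\epsilon_n$ is the standard basis.
\item[(B)] $n=d+1$, $\cN=\{\xi:\xi\cdot\eta\xi=0\}$, and $\epsilon_1,\dots,\epsilon_n$ are the null vectors $(1,\mathbf e_1),\dots,(1,\mathbf e_d),(1,-\mathbf e_1)$.
\end{itemize}
In both, $\Lambda$ is the lattice generated by the $\epsilon_j$, and $\cV$ is the span of $\{\xi\otimes\xi:\xi\in\cN\}$. In case (B), $\cV$ is the space of trace free symmetric matrices, because a quadratic form vanishing on $\cN$ is a multiple of $\eta$. The next lemma is a quantitative form of the decomposition of Nash \cite{N54}.

\begin{lem}[Decomposition]\label{lem_dec}
Let $O\subset\R^N$ be open and $L\ge2$. Let $A\in C^\infty(O;\cV)$ be $L$-Lipschitz, with $L^{-1}\le A\le L$. Then there are packets $(b_j,\xi_j)$, $1\le j\le J$, with $\xi_j\in\Lambda\cap\cN$, such that
\[
A=\sum_jb_j^2\,\xi_j\otimes\xi_j,\qquad |\xi_j|\le L^C,\qquad
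\|b_j\|_{C^r}\le(L+\|A\|_{C^r})^{C_r}\quad(r\ge0).
\]
For $j\le n$ we have $\xi_j\equiv\epsilon_j$ and $b_j\ge L^{-C}$. The numbers $J$, $C$, $C_r$ depend only on $n$, $N$ and (for $C_r$) on $r$.
\end{lem}

\begin{proof}
We need two facts, both clear in case (A).

First, each $A\in\cV$ with $A\ge0$ is a sum of $n$ matrices $v\otimes v$ with $v\in\cN$ (compare \cite{SZ}). In case (B) write $A=BB^T$. The symmetric matrix $B^T\eta B$ has ordinary trace zero, so $Q^TB^T\eta BQ$ has zero diagonal for some orthogonal $Q$. Take the columns of $BQ$.

Second, for $0<\delta<1$, each unit vector of $\cN$ is within $\delta$ of a real multiple of some $\xi\in\Lambda\cap\cN$ with $0<|\xi|\lesssim\delta^{-2}$. In case (B) use the map
\[
(a,b)\mapsto(b^2+|a|^2,\ b^2-|a|^2,\ 2ba)
\]
from $\R^{d-1}\times\R$ onto the forward null cone. Approximate $(a,b)$ by a rational point, clear denominators, and multiply by the index of $\Lambda$ in $\Z^n$.

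In particular there is a finite set $\Xi\subset\Lambda\cap\cN$, containing the $\epsilon_j$, and there are linear forms $l_\xi$, such that $B=\sum_{\xi\in\Xi}l_\xi(B)\,\xi\otimes\xi$ for all $B\in\cV$. Put $A_0=cL^{-1}\sum_{\Xi}\xi\otimes\xi$, with $c$ so small that $A\ge A_0$.

Let $\delta=L^{-C_1}$, and $\chi_i(x)=\prod_a\chi(x_a/\delta-i_a)$ for $i\in\Z^N$. Whenever $\supp\chi_i$ meets $O$, choose $x_i$ in the intersection. The two facts give $c_{ij}\in\R$ and $\xi_{ij}\in\Lambda\cap\cN$, $1\le j\le n$, of size at most $L^C$, such that
\[
\Big|A(x_i)-A_0-\sum_jc_{ij}^2\,\xi_{ij}\otimes\xi_{ij}\Big|\le\delta .
\]
The $\cV$-valued function $B=A-A_0-\sum_{i,j}(c_{ij}\chi_i)^2\xi_{ij}\otimes\xi_{ij}$ is then $O(L\delta)$. For $C_1$ large we get $|l_\xi(B)|\le c/(2L)$, and
\[
A=\sum_{\xi\in\Xi}\big(cL^{-1}+l_\xi(B)\big)\,\xi\otimes\xi+\sum_{i,j}(c_{ij}\chi_i)^2\,\xi_{ij}\otimes\xi_{ij}.
\]
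In the first sum take square roots of the coefficients. In the second, merge the terms with the same $j$ and the same class of $i$ modulo $2\Z^N$, which have disjoint supports. The bounds follow from the chain rule.
\end{proof}

\subsection{Isometric immersions}
We need a version of the theorem of Nash \cite{N56} with uniform bounds. We include the proof, which follows G\"unther \cite{Gun}.

\begin{lem}[Uniform immersion]\label{lem_nash}
Let $g\in C_b^\infty(\R^n)$ be a uniformly positive definite field of symmetric $n\times n$ matrices. Then $g=G(Y)$ for some $Y\in C_b^\infty(\R^n;\R^N)$ with $|Y|=1$, where $N$ depends only on $n$.
\end{lem}

\begin{proof}
Let $y_0=c\,(e^{i\xi\cdot x})_\xi$, where $\xi$ runs over the vectors $\mathbf e_a$ and $\mathbf e_a+\mathbf e_b$ with $a<b$. Take $c>0$ so small that $g-G(y_0)$ is uniformly positive. The vectors $\partial_ay_0$ and $\partial_{ab}y_0$, $a\le b$, are linearly independent at every point. Write $g-G(y_0)=\sum b_j^2\xi_j\otimes\xi_j$ by Lemma \ref{lem_dec}. For $y_1=(\lambda^{-1}b_je^{i\lambda\xi_j\cdot x})_j$ we have
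\[
G(y_0)+G(y_1)=g-f,\qquad f=-\lambda^{-2}\sum_jG(b_j).
\]

We claim that $G(y_0+v)=G(y_0)+f$ has a solution $v\in C_b^\infty$ when $\lambda$ is large. The product rule gives $\partial_av\cdot\partial_bv=\partial_aQ_b+\partial_bQ_a+Q_{ab}$, where
\begin{align*}
Q_a&=-(1-\Delta)^{-1}(\Delta v\cdot\partial_av),\\
Q_{ab}&=(1-\Delta)^{-1}\Big(\partial_av\cdot\partial_bv+2\Delta v\cdot\partial_{ab}v-2\sum_c\partial_{ac}v\cdot\partial_{bc}v\Big).
\end{align*}
Hence it suffices to solve
\[
v\cdot\partial_ay_0=-Q_a,\qquad 2v\cdot\partial_{ab}y_0=Q_{ab}-f_{ab}.
\]
By the linear independence, this follows from an equation $v=\mathcal A_1Q(v,v)+\mathcal A_2f$ with smooth periodic matrices $\mathcal A_1,\mathcal A_2$. Here $Q$ is bilinear and commutes with translations. By the Schauder estimates it is bounded for the norm $\|\cdot\|$ of $C^{2,1/2}(\R^n)$.

If $\|f\|$ is small, the Picard iterates $v_i$ starting from $0$ stay small and converge in this norm. Leibniz' rule and induction on $|\gamma|$ give $\|\partial^\gamma v_{i+1}\|\le\frac12\|\partial^\gamma v_i\|+C_\gamma$. So the limit lies in $C_b^\infty$, and the claim follows.

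The map $y=(y_0+v,y_1)$ takes values in some $\R^{N'}$ and has $G(y)=g$. Put $Y=(N')^{-1/2}\big(\exp(i\sqrt{N'}\,y^l)\big)_{1\le l\le N'}$, where the $y^l$ are the real components of $y$.
\end{proof}

\section{Statements of main results}\label{sec-results}

From now on $d\ge3$ and $p>1+\frac4{d-2}$.

\begin{defn}[Weak solution]
A \emph{weak solution} of (NLW) on $[0,T]$ is a function $v$ such that $t\mapsto v[t]$ is weakly continuous from $[0,T]$ to $\cE$, $v[0]=(u_0,u_1)$, and the equation holds in distributions on $(0,T)\times\R^d$. It is \emph{admissible} if $E(v[t])\le E(v[0])$ for almost every $t$. It \emph{conserves energy} if $E(v[t])=E(v[0])$ for all $t\in[0,T]$.
\end{defn}

Admissible weak solutions exist for all data in $\cE$ and all $T$, by the compactness method of \cite{Seg,Lio,Str}, which applies to systems without change. We use this fact only in Corollary \ref{cor_nonunique}. Our main result is the following.

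\begin{thm}[Loss of energy]\label{thm_main}
There are an integer $m=m(d)$ and a defocusing potential $F$ of order $p+1$ on $\R^m$ with the following property. For all $E_*>0$ and $\eps>0$ there are $T\in(0,\eps)$ and a solution $u$ of (NLW), smooth on $([0,T]\times\R^d)\setminus\{(T,0)\}$ and supported in $\{|x|<\eps\}$, such that:
\begin{enumerate}
\item[(a)] As $t\uparrow T$, we have $u[t]\rightharpoonup u[T]$ in $\cE$, and
\[
e[u](t,x)\,dx\rightharpoonup E_*\delta_0+e[u](T,x)\,dx
\]
as measures. Moreover $E(u[T])<\eps$, and $E(u[t])=E_*+E(u[T])$ for $t<T$.
\item[(b)] $u$ is the only admissible weak solution on $[0,T]$ with data $u[0]$.
\end{enumerate}
In particular, no weak solution on $[0,T]$ with the data $u[0]\in C_c^\infty\times C_c^\infty$ conserves energy, and no admissible one belongs to $C([0,T];\cE)$.
\end{thm}

The next two statements concern the same potential.

\begin{cor}[Density]\label{cor_dense}
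Let $T_0>0$. The data in $C_c^\infty\times C_c^\infty$ for which (NLW) has no energy conserving weak solution on $[0,T_0]$ are dense in $\cE$.
\end{cor}

\begin{cor}[Failure of unconditional uniqueness]\label{cor_nonunique}
For all $E_*>\eps>0$ there are data of energy less than $\eps$ with two distinct weak solutions on some interval $[0,T]$. One of them is smooth for $t>0$, and has energy at least $E_*$ there.
\end{cor}

\begin{rem}
The range of $p$ is sharp, at least for $d\le7$: in these dimensions smooth solutions are global for every defocusing potential when $p\le1+\frac4{d-2}$ (see \cite[Section 1]{Tao}). We make no claim about the stability of the singularity. Nor do we exclude weak solutions that recover the lost energy after time $T$.
\end{rem}

These results rest on the following local construction.

\begin{thm}[A singular solution]\label{thm_local}
Let
\begin{equation}\label{beta}
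\frac{d+2}{2p}<\beta<\frac d{p+1}.
\end{equation}
There are $m=m(d)$, a positive function $F\in C^\infty(\R^m\setminus\{0\})$ with $F(\lambda y)=\lambda^{p+1}F(y)$ for all $\lambda>0$, constants $K,R_0>0$, and a smooth solution $u$ of $\Box u=\nabla F(u)$ on $\HH_0\cap\{\rho<R_0\}$, such that
\[
|u|^2=K\rho^{-2\beta},\qquad
\liminf_{t\uparrow0}\int_{|x|<|t|}|\partial u(t,x)|^2\,dx>0 .
\]
\end{thm}

The interval \eqref{beta} is nonempty precisely because $(d-2)p>d+2$.

\section{Divergence free tensors}\label{sec-tensor}

\subsection{Radiation from a source}
The complement of $\HH$ is the closed convex cone of half-angle $\pi/3$ about the positive $t$-axis. A vector $k=(1,\omega)$ with $|\omega|\le1$ makes an angle of at most $\pi/4$ with this axis. Hence
\begin{equation}\label{ray}
z-\lambda k\in\HH\quad\text{and}\quad|z-\lambda k|\sim\rho+\lambda\qquad(z\in\HH,\ \lambda\ge0).
\end{equation}
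Let $d\omega$ be the uniform probability measure on the unit sphere of $\R^d$, and $k_\omega=(1,\omega)$. For a vector field $S=(S^0,S')$ on $\HH$ define
\begin{equation}\label{R}
\cR S(z)=\int_0^\infty\!\!\int\big(S^0+d\,(\omega\cdot S')\big)(z-\lambda k_\omega)\;k_\omega\otimes k_\omega\,d\omega\,d\lambda .
\end{equation}

\begin{lem}\label{lem_R}
Let $s>0$. The operator $\cR$ maps $S^{-s-1}$ to $S^{-s}$ and $S^{-s-1}_{\log}$ to $S^{-s}_{\log}$, and it preserves homogeneity. The tensor $\cR S$ is trace free, and $\dv\cR S=S$.
\end{lem}

\begin{proof}
The bounds follow from \eqref{ray} by differentiating under the integral. The trace vanishes since $k_\omega$ is null. Finally $k\cdot\partial\int_0^\infty f(z-\lambda k)\,d\lambda=f(z)$, and $\int(S^0+d\,(\omega\cdot S'))\,k_\omega\,d\omega=S$.
\end{proof}

\subsection{Imploding shells}

\begin{prop}[Positive tensors]\label{prop_tensor}\mbox{}
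\begin{enumerate}
\item[(a)] For each $s\in(0,d)$ there is a trace free, divergence free symmetric tensor $\Theta_s$ on $\HH$, homogeneous of degree $-s$, with $\Theta_s\gtrsim\rho^{-s}$.
\item[(b)] For some $R_1>0$ there is a trace free, divergence free symmetric tensor $\Theta\in S^{-d}_{\log}$ on $\HH\cap\{\rho<R_1\}$ such that
\begin{equation}\label{Theta}
\Theta\gtrsim\rho^{-d}\tau^{-2d-2},\qquad\liminf_{t\uparrow0}\int_{|x|<|t|}\Theta^{00}\,dx>0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Write $q=-t$, $r=|x|$ and $\hat x=x/r$. The shell will lie at distance about $h(q)$ inside the light cone, and will have energy proportional to $w(q)$. We take
\begin{align*}
&h=(1-v_0)q,\quad w=q^{d-s},\quad v_0=(1+d-s)^{-1/2}&&\text{in case (a)},\\
&h=q/\log^2(1/q),\quad w=\exp\big(2/\log(1/q)\big)&&\text{in case (b)}.
\end{align*}
In case (a), $q$ ranges over $(0,\infty)$. In case (b), $0<q<2q_0$ with $q_0$ small.

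\emph{Step 1. The shell.} Let $\psi\ge0$ be a smooth function with $\psi(1)>0$, supported in a small neighbourhood of $1$. Put
\[
\zeta=\frac{q-r}{h},\qquad v=1-\zeta h',\qquad M=r^{1-d}\,\frac wh\,\psi(\zeta),\qquad\kappa=\frac{w'}w,
\]
and define
\[
\Sigma^{00}=M,\qquad\Sigma^{0i}=-Mv\hat x_i,\qquad
\Sigma^{ij}=Mv^2\hat x_i\hat x_j+M\,\frac{1-v^2}{d-1}\,(\delta_{ij}-\hat x_i\hat x_j).
\]
On the support of $M$ we have $r\sim q$ and $0<v<1$. So $\Sigma$, extended by zero, is smooth, trace free and nonnegative.

The derivative $\mathcal D=\partial_t-v\partial_r$ satisfies $\mathcal D\zeta=0$ and $\mathcal Dv=\zeta h''$. Also $\partial_rv=h'/h$. With $\bar M=r^{d-1}M$, the time component and the radial component of $r^{d-1}\dv\Sigma$ are therefore
\begin{gather*}
\partial_t\bar M-\partial_r(v\bar M)=-\kappa\bar M,\\
-\partial_t(v\bar M)+\partial_r(v^2\bar M)-\frac{1-v^2}r\bar M
=\Big(\kappa v-\zeta h''-\frac{1-v^2}r\Big)\bar M .
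\end{gather*}
That is,
\[
\dv\Sigma=-\kappa M\,(1,\Upsilon\hat x),\qquad
\Upsilon=-v+\frac1\kappa\Big(\zeta h''+\frac{1-v^2}r\Big).
\]
In case (a) we have $r=vq$, so $\Upsilon=-v+\frac{1-v^2}{(d-s)v}$. This vanishes at $\zeta=1$, where $v=v_0$. In case (b) put $l=\log(1/q)$. As $q\to0$,
\[
\kappa=\frac2{ql^2},\qquad h''=O\Big(\frac1{ql^3}\Big),\qquad\frac{1-v^2}r=\frac{2\zeta+o(1)}{ql^2},
\]
so $\Upsilon=\zeta-1+o(1)$. Choosing $\supp\psi$ and $q_0$ small, we have $|\Upsilon|\le\frac1{2d}$ on $\supp M$ in both cases.

\emph{Step 2. The radiation.} Let $S=\kappa M(1,\Upsilon\hat x)$. In case (b), multiply it by a nonnegative cutoff in $q$ which equals $1$ for $q\le q_0$ and $0$ for $q\ge\frac32q_0$. The required tensor is $\Sigma+\cR S$. By Lemma \ref{lem_R} it is trace free, and it is divergence free (for $\rho<q_0$ in case (b)). In case (a) it is homogeneous of degree $-s$. In case (b) each derivative of $\Sigma$ or $S$ costs at most a factor $O(\tau^2/\rho)$, so it lies in $S^{-d}_{\log}$.

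The scalar factor in \eqref{R} is at least $\frac12S^0\ge0$. In particular $\cR S\ge0$. In case (b) this gives
\[
\int_{|x|<|t|}\Theta^{00}\,dx\ge\int M\,dx\sim w(q)\ge1 .
\]

\emph{Step 3. The lower bound.} Let $z=(t,x)\in\HH$, with $\rho$ small in case (b). Then $\rho/3\le|x|-t\le2\rho$. Let $\omega$ lie in the spherical cap of small fixed radius $c_1$ about $\hat x$ (any such cap if $x=0$). We follow $q$, $r$ and $\zeta$ along the ray $z-\lambda k_\omega$.

At $\lambda=|x|$ we have $q=|x|-t$ and $r\le c_1\rho$, so $\zeta>1$. For $\lambda\ge|x|$, the function $q-r$ is nondecreasing and stays in $[\rho/4,2\rho]$. Meanwhile $h(q)$ increases beyond $2\rho$, and in case (b) it does so before $q=q_0$. Hence $\zeta=1$ at some point of the ray. There $h(q)\sim\rho$, so $q\sim\rho$ in case (a) and $q\sim\rho\tau^2$ in case (b).

Near this point $|d\zeta/d\lambda|\lesssim1/\rho$. So $\psi(\zeta)\gtrsim1$ on an interval of length $\gtrsim\rho$, and
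\[
\int_0^\infty S^0(z-\lambda k_\omega)\,d\lambda\gtrsim\kappa\,w\,q^{1-d}.
\]
The right side is comparable to $\rho^{-s}$ in case (a), and to $\rho^{-d}\tau^{-2d-2}$ in case (b). The integral of $k_\omega\otimes k_\omega$ over the cap is uniformly positive definite, and the lower bounds follow.
\end{proof}

\begin{lem}[Prescribed trace and divergence]\label{lem_P}
Let $0<s<d$ and $K>0$. Let a function $B$ and a vector field $S$ on $\HH$ be homogeneous of degrees $-s$ and $-s-1$. Then there is a symmetric tensor $P$, homogeneous of degree $-s$, with
\[
\tr P=B,\qquad\dv P=S,\qquad P\ge K\rho^{-s}.
\]
\end{lem}

\begin{proof}
Take $P=\frac B{d+1}\eta+\cR\big(S-\frac1{d+1}\eta\,\partial B\big)+K'\Theta_s$ with $K'$ large.
\end{proof}

\section{The singular solution}\label{sec-singular}

In this section we prove Theorem \ref{thm_local}. Put
\[
\nu=\tfrac12\beta(p-1),\qquad\sigma=\beta(p+1)=2\beta+2\nu .
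\]
Supercriticality gives $\frac{d+2}{2p}>\frac2{p-1}$. So \eqref{beta} implies
\begin{equation}\label{exponents}
\nu>1,\qquad 2\beta+2<\sigma<d,\qquad\beta p>\max\big\{\tfrac d2+1,\ \beta+1+\nu,\ \beta+2\big\}.
\end{equation}

Let $\varphi=\frac{1+\sqrt5}2$ and $\mathcal O=\Z+\Z\varphi$. A bar denotes Galois conjugation in $\mathbb Q(\sqrt5)$. We have $\varphi\bar\varphi=-1$. Thus $\varphi$ is a unit of the ring $\mathcal O$, and $\varphi^k,\varphi^{k+1}$ is a $\Z$-basis of $\mathcal O$ for each $k\in\Z$. We divide $\HH$ into blocks by setting
\[
\ell=\nu^{-1}\log\varphi,\quad\rho_k=e^{-k\ell},\quad\chi_k=\chi(\tau/\ell-k),\quad O=\HH\cap\{e^{-\ell}<\rho<e^\ell\}.
\]
Then $\rho_k^{-\nu}=\varphi^k$, $\sum\chi_k^2=1$, and $\chi_k$ is supported in $\rho_kO$. On $O$, a bound on the gradient implies a Lipschitz bound.

\subsection{The background}
The phases of the background waves will be linear combinations of
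\[
X^\alpha=z^\alpha\quad(0\le\alpha\le d),\qquad X^{d+1}=\rho,\qquad X^{d+2}=\rho^{1-\nu}.
\]
Let $D_k=\operatorname{diag}(\varphi^k,\dots,\varphi^k,1)$, a matrix of size $d+3$.

\begin{lem}\label{lem_Gamma}
There are a function $V$, homogeneous of degree $-\sigma$ and positive on $\HH_0$, and a symmetric matrix field $\Gamma=(\Gamma_{AB})_{0\le A,B\le d+2}$ on $\HH$, with the following properties. On $O$, the field $\Gamma$ is uniformly positive definite and belongs to $C_b^\infty$. Moreover
\begin{equation}\label{Gamma_scale}
\Gamma(\rho_kz)=\rho_k^{-2\beta}D_k\Gamma(z)D_k\qquad(k\in\Z),
\end{equation}
and the vector fields $J_A=\sum_B\Gamma_{AB}\,\eta\,\partial X^B$ satisfy
\begin{equation}\label{currents}
\dv J_A=0,\quad\sum_AJ_A\cdot\partial X^A=-(p+1)V,\quad\sum_A(\partial^2X^A)J_A=-\tfrac{p-1}2\,\partial V .
\end{equation}
\end{lem}

\begin{proof}
We first choose $J_{d+2}$, $V$ and $J_{d+1}$. Let $s=\sigma-\nu\in(0,d)$, let $\mathbf e_0=(1,0,\dots,0)$, and put
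\begin{gather*}
J_{d+2}=\rho^{-s}\hat z-(d-s)\Big(\int_0^\infty|z-\lambda\mathbf e_0|^{-s-1}d\lambda\Big)\mathbf e_0,\\
V=-\frac{J_{d+2}\cdot\partial X^{d+2}}{p+1}=\frac{\nu-1}{p+1}\,\rho^{-\nu}J_{d+2}\cdot\hat z .
\end{gather*}
By \eqref{ray}, $J_{d+2}$ is homogeneous of degree $-s$. It is divergence free, because $\dv(\rho^{-s}\hat z)=(d-s)\rho^{-s-1}$. For $t\le0$ we have $J_{d+2}\cdot\hat z\ge\rho^{-s}$, so $V>0$ on $\HH_0$.

The vector field $Z=-\frac{p-1}2\partial V-(\partial^2X^{d+2})J_{d+2}$ is homogeneous of degree $-\sigma-1$. By Euler's identity,
\[
z\cdot Z=\tfrac{p-1}2\,\sigma V-\nu(p+1)V=0.
\]
Put
\[
J_{d+1}=\rho Z-(d-\sigma)^{-1}\dv(\rho Z)\,z .
\]
This field is divergence free, since $\dv(fz)=(d-\sigma)f$ for $f$ homogeneous of degree $-\sigma-1$. The matrix $\rho\,\partial^2\rho$ is the orthogonal projection onto $z^\perp$, so $(\partial^2X^{d+1})J_{d+1}=Z$. As $\partial^2X^\alpha=0$ for $\alpha\le d$, the last identity in \eqref{currents} holds.

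Now set $\Gamma_{d+1,d+1}=\rho^{-\sigma}$, $\Gamma_{d+2,d+2}=\rho^{-2\beta}$, $\Gamma_{d+1,d+2}=0$, and
\[
(\Gamma_{A\alpha})_{0\le\alpha\le d}=\eta J_A-\Gamma_{AA}\,\partial X^A\qquad(A=d+1,\,d+2).
\]
These entries reproduce the chosen $J_{d+1}$ and $J_{d+2}$. Write the remaining block as $(\Gamma_{\alpha\gamma})_{\alpha,\gamma\le d}=\eta P\eta$. Then $J_\alpha-P\eta\,\mathbf e_\alpha$ for $\alpha\le d$, and $\sum_AJ_A\cdot\partial X^A-\tr P$, do not depend on $P$ and are homogeneous of degree $-\sigma$. So the remaining conditions in \eqref{currents} prescribe $\dv P$ and $\tr P$.

Lemma \ref{lem_P} gives such a $P$, homogeneous of degree $-\sigma$, with $P\ge K\rho^{-\sigma}$. For large $K$ the matrix $\Gamma$ is uniformly positive on $O$. The degrees of homogeneity of its entries give \eqref{Gamma_scale}.
\end{proof}

\subsection{The oscillating components}
Let $\Lambda$ be the lattice of setting (B). Put
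\[
\LL=\mathcal O^{d+3}\times(\Lambda+\varphi\Lambda)\subset\R^{d+3}\times\R^{d+1},\qquad
\mathbf X(z)=(X^0,\dots,X^{d+2};z).
\]
The group $\LL$ is free abelian of rank $2(2d+4)$. To a packet $(a_j,n_j)$ with values in $\LL$ we attach
\[
\Phi_j=n_j\cdot\mathbf X,\qquad\mu_j=-\partial\Phi_j\cdot\eta\,\partial\Phi_j,\qquad
g_j=\Box a_j+i\big(2\,\partial a_j\cdot\eta\,\partial\Phi_j+a_j\Box\Phi_j\big),
\]
so that
\begin{equation}\label{boxwave}
\Box(a_je^{i\Phi_j})=(\mu_ja_j+g_j)e^{i\Phi_j},\qquad
a_j\operatorname{Im}g_j=\dv(a_j^2\,\eta\,\partial\Phi_j).
\end{equation}

\begin{prop}[The waves]\label{prop_waves}
There are $R_2,\delta>0$ and packets $(a_j,n_j)$, $j\in\cJ=\cJ_1\cup\cJ_2$, on $\HH\cap\{\rho<R_2\}$ with values in $\LL$. Their number depends only on $d$, and they have the following properties.
\begin{enumerate}
\item[(i)] For every additive map $\vartheta:\LL\to\R$ we have $\sum_j\vartheta(n_j)\,a_j\operatorname{Im}g_j=0$.
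\item[(ii)] The packets with $j\in\cJ_1$ are defined on all of $\HH$. They satisfy $a_j(\rho_2z)=\rho_2^{-\beta}a_j(z)$ and $\mu_j(\rho_2z)=\rho_2^{-2\nu}\mu_j(z)$, and
\[
\sum_{\cJ_1}\mu_ja_j^2=(p+1)V,\qquad\sum_{\cJ_1}\mu_ja_j\,\partial a_j=\partial V.
\]
\item[(iii)] $\mu_j=0$ for $j\in\cJ_2$, and $\sum_{\cJ_2}a_j^2|\partial\Phi_j|^2=2\Theta^{00}$.
\item[(iv)] $a_j\in S^{-\beta}$ and $g_j\in S^{-\beta p+\delta}$ for all $j$.
\item[(v)] For each large $k$ there is a set $\mathcal B_k\subset\cJ$ such that the following holds on $\{|\tau/\ell-k|\le\frac23\}$. For $j\in\mathcal B_k$, $n_j$ is constant and $a_j\ge e^{-2\sqrt k}\rho^{-\beta}$. These $n_j$ form a $\Z$-basis of $\LL$. In this basis the coordinates of every $n_j$, $j\in\cJ$, are at most $k^C$ in absolute value.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c_0=(1+\varphi^2)^{-1/2}$. The packets will come in pairs $(c_0a,n)$, $(c_0a,\varphi n)$, which we call the \emph{double} of $(a,n)$. The double contributes $a^2n\otimes n$ to the sum $\sum a_j^2\,n_j\otimes n_j$. Since $1+\varphi\bar\varphi=0$, it contributes nothing to $\sum a_j^2\,\bar n_j\otimes n_j$. Thus
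\begin{equation}\label{galois}
\sum_ja_j^2\,\bar n_j\otimes n_j=0 .
\end{equation}

\emph{The family $\cJ_1$.} Apply Lemma \ref{lem_dec}(A) to $\Gamma$ on $O$, to get packets $(b_i,\xi_i)$. For $k\in\Z$ take the doubles of
\[
a=\rho_k^{-\beta}\chi_k(z)\,b_i(z/\rho_k),\qquad n=\big(D_k\xi_i(z/\rho_k);\,0\big).
\]
Merge the corresponding packets for all even $k$, and likewise for all odd $k$. By \eqref{Gamma_scale},
\begin{equation}\label{sum1}
\sum_{\cJ_1}a_j^2\,n_j\otimes n_j=\Gamma\oplus0 .
\end{equation}
On the $k$-th block, $\partial\Phi_j(\rho_kz)$ is $\rho_k^{-\nu}$ times a function of $z\in O$ that does not depend on $k$. This gives the scaling laws in (ii). It also gives $a_j\in S^{-\beta}$ and $g_j\in S^{-\beta-1-\nu}$.

By \eqref{sum1} and \eqref{currents}, we have $\sum_{\cJ_1}\mu_ja_j^2=-\sum_AJ_A\cdot\partial X^A=(p+1)V$. Since $\partial\mu_j=-2(\partial^2\Phi_j)\,\eta\,\partial\Phi_j$, we also have
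\[
2\sum_{\cJ_1}\mu_ja_j\partial a_j=(p+1)\partial V-\sum_{\cJ_1}a_j^2\partial\mu_j
=(p+1)\partial V+2\sum_A(\partial^2X^A)J_A=2\,\partial V .
\]
This proves (ii).

\emph{The family $\cJ_2$.} For large $k$, let $A_k(z)=\rho_k^d\,\eta\,\Theta(\rho_kz)\,\eta$ on $O$. By Proposition \ref{prop_tensor}(b), Lemma \ref{lem_dec}(B) applies to $A_k$ with $L=k^C$, and $\|A_k\|_{C^r}\le k^{C_r}$. We get packets $(b_i^k,\xi_i^k)$ with $\xi^k_i$ null, $|\xi_i^k|\le k^C$ and $\|b_i^k\|_{C^r}\le k^{C_r}$.

Let $l_k$ be the least integer with $\varphi^{l_k}\ge e^{\sqrt k}\rho_k^{\beta-d/2}$. Take the doubles of
\[
a=\varphi^{-l_k}\rho_k^{-d/2}\chi_k(z)\,b_i^k(z/\rho_k),\qquad n=\big(0;\,\varphi^{l_k}\xi_i^k(z/\rho_k)\big),
\]
and merge according to the parity of $k$. For small $\rho$,
\begin{equation}\label{sum2}
\sum_{\cJ_2}a_j^2\,n_j\otimes n_j=0\oplus\eta\Theta\eta .
\end{equation}
These phases are locally linear with null gradient, so $\mu_j=\Box\Phi_j=0$. The ordinary trace of $\eta\Theta\eta$ is $2\Theta^{00}$, which gives (iii).

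We have $\varphi^{-l_k}\rho_k^{-d/2}\sim e^{-\sqrt k}\rho_k^{-\beta}$, and $e^{-\sqrt k}k^{C_r}$ is bounded in $k$. Hence $a_j\in S^{-\beta}$. Also $\operatorname{Im}g_j\in S_{\log}^{-d/2-1}$. Now (iv) follows for both families from \eqref{exponents}.

\emph{Property (i).} The real vector space of additive maps $\LL\to\R$ is spanned by the coordinates of $n$ and the coordinates of $\bar n$. By \eqref{boxwave}, we must show that the field $\sum_j\vartheta(n_j)a_j^2\,\eta\,\partial\Phi_j$ is divergence free for each of these. For a coordinate of $\bar n$ the field vanishes, by \eqref{galois}. For a coordinate of $n$ it is one of the $J_A$, by \eqref{sum1}, or up to sign a column of $\Theta$, by \eqref{sum2}.

\emph{Property (v).} Let $\mathcal B_k$ consist of the doubles, on the $k$-th block and in both families, of the packets with $\xi\equiv\epsilon_i$ provided by Lemma \ref{lem_dec}. That lemma gives the lower bound on their amplitudes. Their vectors $n_j$ form a $\Z$-basis of $\LL$, because consecutive powers of $\varphi$ form a basis of $\mathcal O$. Only the blocks $k-1$, $k$, $k+1$ meet the region in question. The bound on the coordinates follows, since $|l_{k\pm1}-l_k|$ is bounded and all the vectors $\xi$ involved are $O(k^C)$.
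\end{proof}

\subsection{The slow components}
To allow the potential to recover $z$ from the value of the solution, we add the components
\[
\mathbf k=\rho^{-\beta}\big(\hat z,\ e^{i\pi\tau/\ell},\ 1/\tau\big)\in\R^{d+1}\times\C\times\R .
\]
We may assume $R_2<1/e$. Then $\mathbf a=((a_j)_{j\in\cJ},\mathbf k)$ belongs to $S^{-\beta}$.

\begin{lem}\label{lem_slow}
There are $K>0$ and a vector valued $\mathbf c\in S^{-\beta}$ on $\Omega=\{t<\rho/4,\ \rho<R_2/2\}$, whose number of components depends only on $d$, such that $\mathbf w=(\mathbf a,\mathbf c)$ satisfies
\[
|\mathbf w|^2=K\rho^{-2\beta},\qquad\mathbf w\cdot\Box\mathbf w=0,\qquad\partial_\alpha\mathbf w\cdot\Box\mathbf w=0\quad(0\le\alpha\le d).
\]
\end{lem}

\begin{proof}
For any map $\mathbf w$, with $P_{\mathbf w}=\eta\,G(\mathbf w)\,\eta$, the product rule gives
\[
\mathbf w\cdot\Box\mathbf w=\tfrac12\Box|\mathbf w|^2-\tr P_{\mathbf w},\qquad
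\eta\,(\partial_\alpha\mathbf w\cdot\Box\mathbf w)_\alpha=\dv P_{\mathbf w}-\tfrac12\eta\,\partial\tr P_{\mathbf w}.
\]
Let $B=\frac12\Box\rho^{-2\beta}$. Since $2\beta+2<d$, Lemma \ref{lem_P} gives $P$, homogeneous of degree $-2\beta-2$, with
\[
\tr P=B,\qquad\dv P=\tfrac12\eta\,\partial B,\qquad P\ge(\beta^2+1)\rho^{-2\beta-2}.
\]
It suffices to arrange that $|\mathbf w|^2=K\rho^{-2\beta}$ and $G(\mathbf w)=K\eta P\eta$.

For large $K$ put $W=(K\rho^{-2\beta}-|\mathbf a|^2)^{1/2}$. Then $G(W)\le(K\beta^2+C)\rho^{-2\beta-2}$, with $C$ independent of $K$. Hence, for a fixed large $K$,
\[
g=W^{-2}\big(K\eta P\eta-G(\mathbf a)-G(W)\big)
\]
belongs to $S^{-2}$ and satisfies $g\gtrsim\rho^{-2}$.

Pull $g$ back by the map $(\tau,y)\mapsto e^{-\tau}y/|y|$, where $y\in\R^{d+1}$ and $\frac12<|y|<2$, and add $(d|y|)^2$. This is a uniformly positive metric with bounded derivatives on a region of $\R^{d+2}$. Interpolate it with the Euclidean metric, using a $C_b^\infty$ cutoff equal to $1$ at the points $(\tau,\hat z)$ with $z\in\Omega$. Apply Lemma \ref{lem_nash}, and restrict to $|y|=1$. We obtain $Y\in S^0$ on $\Omega$ with $|Y|=1$ and $G(Y)=g$. Take $\mathbf c=WY$, for which $G(\mathbf c)=G(W)+W^2g$.
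\end{proof}

Let $\mathbb T$ be the torus of homomorphisms $\theta$ from $\LL$ to the unit circle. For $(z,\theta)\in\Omega\times\mathbb T$ define the vectors in $\R^m$
\begin{align*}
U(z,\theta)&=\big((a_j\theta(n_j))_j,\ \mathbf k,\ \mathbf c\big),\\
f_0(z,\theta)&=\big((\mu_ja_j\theta(n_j))_j,\ 0,\ 0\big),\\
f_1(z,\theta)&=\big((g_j\theta(n_j))_j,\ \Box\mathbf k,\ \Box\mathbf c\big).
\end{align*}
This fixes $m=m(d)$. The solution is
\[
u(z)=U(z,\theta_z),\qquad\theta_z(n)=e^{in\cdot\mathbf X(z)}.
\]
We have $|U|^2=K\rho^{-2\beta}$. By Proposition \ref{prop_waves}(iii), $|\partial u|^2\ge2\Theta^{00}$, so \eqref{Theta} gives the concentration of energy. By \eqref{boxwave},
\begin{equation}\label{boxu}
\Box u(z)=(f_0+f_1)(z,\theta_z).
\end{equation}

A tangent vector to $\mathbb T$ is an additive map $\vartheta:\LL\to\R$, and $\partial_\vartheta\theta(n)=i\vartheta(n)\theta(n)$. So Lemma \ref{lem_slow} and Proposition \ref{prop_waves}(i) say that, on $\Omega\times\mathbb T$,
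\begin{equation}\label{orth}
f_1\cdot U=0,\qquad f_1\cdot\partial_\alpha U=0,\qquad f_1\cdot\partial_\vartheta U=0.
\end{equation}

\subsection{The potential}
In view of \eqref{boxu}, the next proposition completes the proof of Theorem \ref{thm_local}.

\begin{prop}
There is a positive $F\in C^\infty(\R^m\setminus\{0\})$, homogeneous of degree $p+1$, such that $\nabla F(U(z,\theta))=(f_0+f_1)(z,\theta)$ for all $\theta\in\mathbb T$ and all sufficiently small $z\in\HH_0$.
\end{prop}

\begin{proof}
Write $y\in\R^m$ as $((y_j)_{j\in\cJ},y',y'',y''',y_{\mathbf c})$, where $(y',y'',y''')\in\R^{d+1}\times\C\times\R$ corresponds to $\mathbf k$.

\emph{Step 1. The force $f_0$.} For $j\in\cJ_1$, multiply $\mu_j$ by a cutoff equal to $1$ on $\supp a_j$ and invariant under $z\mapsto\rho_2z$. We may thus regard $\mu_j$ as a smooth function on $\HH$, without affecting Proposition \ref{prop_waves}(ii).

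On the open cone $\mathcal U=\{y'\in\HH,\ y''\ne0\}$, define $z\in\HH$ and $\lambda>0$ by
\[
\hat z=y'/|y'|,\qquad e^{i\pi\tau/\ell}=y''/|y''|,\qquad\lambda=\rho^\beta|y'|,
\]
and set
\[
H(y)=\lambda^{p+1}V(z)+\tfrac12\lambda^{p-1}\sum_{\cJ_1}\mu_j(z)\big(|y_j|^2-\lambda^2a_j(z)^2\big).
\]
The point $z$ is determined only up to a factor in $\rho_2^{\Z}$. By the scaling laws, $H$ does not depend on the choice. So $H$ is smooth on $\mathcal U$ and homogeneous of degree $p+1$.

At $y=U(z,\theta)$ we may take $\lambda=1$, and $|y_j|^2=a_j^2$. There $H=V$, and by Proposition \ref{prop_waves}(ii) and (iii),
\[
dH=\Big((p+1)V-\sum\mu_ja_j^2\Big)d\lambda+\Big(dV-\sum\mu_ja_j\,da_j\Big)+\sum\mu_j\,y_j\cdot dy_j=f_0\cdot dy .
\]

Let $\mathcal K$ be the closure of the set of directions $U/|U|$ with $z\in\HH_0\cap\Omega$ and $\theta\in\mathbb T$. On $\mathcal K$ we have $|y'|=|y''|=K^{-1/2}$ and $y'\in\HH_0$, so $\mathcal K$ is a compact subset of $\mathcal U$. Since $V\gtrsim\rho^{-\sigma}\sim|U|^{p+1}$ on $\HH_0$, we have $H>0$ on $\mathcal K$.

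Choose a smooth function $0\le\Psi\le1$, homogeneous of degree $0$ and equal to $1$ near $\mathcal K$. We require its support on the unit sphere to be a compact subset of $\{y\in\mathcal U:\ H>0,\ (y')^0<|y'|/4\}$. Then
\[
F_0=\Psi H+(1-\Psi)|y|^{p+1}
\]
is smooth and positive on $\R^m\setminus\{0\}$, and $\nabla F_0(U)=f_0$ for $z\in\HH_0\cap\Omega$.

\emph{Step 2. The force $f_1$.} Near $\supp\Psi$, and where $y'''>0$, we now define
\[
\tau(y)=|y'|/y''',\qquad z(y)=e^{-\tau(y)}y'/|y'|,\qquad\lambda(y)=e^{-\beta\tau(y)}|y'|.
\]
If $y_j\ne0$ for all $j\in\mathcal B_k$, Proposition \ref{prop_waves}(v) gives a unique $\theta_k(y)\in\mathbb T$ with
\[
\theta_k(y)(n_j)=y_j/|y_j|\qquad(j\in\mathcal B_k).
\]
Let $\tilde\chi\in C_c^\infty((-\frac23,\frac23))$ satisfy $\sum_k\tilde\chi(\cdot-k)=1$. Let $\varsigma\in C_c^\infty((\frac12,2))$ equal $1$ near $1$. Put
\begin{gather*}
\omega_k(y)=\tilde\chi\big(\tau(y)/\ell-k\big)\prod_{j\in\mathcal B_k}\varsigma\Big(\frac{|y_j|}{\lambda(y)\,a_j(z(y))}\Big),\\
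H_k(y)=\lambda(y)^p\,f_1\big(z(y),\theta_k(y)\big)\cdot y,\qquad F_1=\sum_{k\ge k_0}\Psi\,\omega_kH_k .
\end{gather*}
For large $k$ the $k$-th term, extended by zero, is smooth on $\R^m\setminus\{0\}$ and homogeneous of degree $p+1$.

We estimate this term on the unit sphere. On its support, $|y'|\sim1$ and $y'''\sim1/k$. For $j\in\mathcal B_k$ we also have
\[
|y_j|\sim\lambda a_j=|y'|\rho^\beta a_j\gtrsim e^{-2\sqrt k}.
\]
The functions $\rho^\beta a_j$ have bounded derivatives in $(\tau,\hat z)$. Hence the derivatives of order at most $r$ in $y$ of $\tau$, $\hat z$, $\omega_k$ and $y_j/|y_j|$, $j\in\mathcal B_k$, are $O(e^{C_r\sqrt k})$.

Next, $\lambda^pf_1=|y'|^p\rho^{\beta p}f_1$. Regard $\rho^{\beta p}f_1$ as a function of $\tau$, $\hat z$, and the arguments of $\theta(n_j)$ for $j\in\mathcal B_k$. By Proposition \ref{prop_waves}(iv), (v) and by \eqref{exponents}, after decreasing $\delta$, its derivatives of order at most $r$ are $O(k^{C_r}e^{-\delta\ell k})$. Altogether,
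\[
\|\Psi\,\omega_kH_k\|_{C^r(\{|y|=1\})}\le C_r\,e^{C_r\sqrt k-\delta\ell k}.
\]
So the series converges in every $C^r$, and $F_1$ is smooth on $\R^m\setminus\{0\}$. If $k_0$ is large, then $|F_1|\le\frac12F_0$.

Finally let $y=U(z,\theta)$ with $z\in\HH_0$ and $\tau>(k_0+1)\ell$. Then $z(y)=z$, $\lambda(y)=1$ and $\Psi(y)=1$. Also $\theta_k(y)=\theta$ whenever $|\tau/\ell-k|\le\frac23$, and $\sum_k\omega_k(y)=1$. The first identity in \eqref{orth} lets us write
\[
H_k=\lambda^pf_1(z,\theta_k)\cdot\big(y-\lambda U(z,\theta_k)\big)
\]
throughout the domain of $H_k$. At our point the last factor vanishes. So $H_k=0$ there, and by \eqref{orth},
\[
dH_k=f_1\cdot\big(dy-d(\lambda U)\big)=f_1\cdot dy .
\]
Thus $\nabla F_1(U)=f_1$, and $F=F_0+F_1$ has the required properties.
\end{proof}

\section{Loss of energy}\label{sec-loss}

\subsection{Weak--strong uniqueness}
For scalar equations the next lemma is due to Struwe \cite{St06}. His argument applies to systems, as follows.

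\begin{lem}\label{lem_ws}
Let $F$ be a defocusing potential of order $p+1$, and let $u$ be a smooth, compactly supported solution on $[0,T]\times\R^d$. Then every admissible weak solution $v$ with $v[0]=u[0]$ equals $u$.
\end{lem}

\begin{proof}
Let $w=v-u$. Then $E(v[t])-E(u[t])=I_1(t)+I_2(t)$, where
\begin{align*}
I_1&=\int u_t\cdot w_t+\nabla u\cdot\nabla w+\nabla F(u)\cdot w\,dx,\\
I_2&=\int\tfrac12|\partial w|^2+F(u+w)-F(u)-\nabla F(u)\cdot w\,dx .
\end{align*}
Test the equation for $w$ with $u_t$, and use the equation for $u$. This gives
\[
I_1(t)=-\int_0^t\!\!\int u_t\cdot\big(\nabla F(u+w)-\nabla F(u)-\nabla^2F(u)w\big)\,dx\,dt'.
\]
The function $u$ is bounded. Taylor's formula for bounded $w$, and homogeneity for large $w$, give
\begin{align*}
|\nabla F(u+w)-\nabla F(u)-\nabla^2F(u)w|&\le C\big(|w|^2+|w|^{p+1}\big),\\
F(u+w)-F(u)-\nabla F(u)\cdot w&\ge c|w|^{p+1}-C|w|^2 .
\end{align*}
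By admissibility, $I_2\le-I_1$ for almost every $t$. Also $\|w(t)\|_2^2\le T\int_0^t\|w_t\|_2^2\,dt'$. So the bounded function $N=\|\partial w\|_2^2+\|w\|_2^2+\|w\|_{p+1}^{p+1}$ satisfies $N(t)\le C\int_0^tN\,dt'$ almost everywhere. Gronwall's inequality gives $w=0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm_main}}
Let $F_{\mathrm{hom}}$ and $\tilde u$ be the potential and the solution of Theorem \ref{thm_local}. Put $F(y)=\pi(|y|)F_{\mathrm{hom}}(y)$. Here $\pi$ is smooth and nondecreasing on $[0,\infty)$, vanishes to infinite order at $0$, is positive on $(0,\infty)$, and equals $1$ on $[1,\infty)$. Then $F$ is a defocusing potential of order $p+1$, and $y\cdot\nabla F\ge(p+1)F$.

\emph{Step 1. The limit measure.} Near the origin $|\tilde u|\ge1$, so $\tilde u$ solves the equation with potential $F$ there. Let $\phi\in C_c^\infty(\R^d)$ be nonnegative, have small support, and equal $1$ near $0$. Then
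\[
\frac d{dt}\int\phi\,e[\tilde u]\,dx=-\int\sum_i\partial_i\phi\;\partial_i\tilde u\cdot\tilde u_t\,dx
\]
is bounded as $t\uparrow0$. So $\int\phi\,e[\tilde u](t)\,dx$ has a finite limit, and by Fatou's lemma $e[\tilde u](0,\cdot)$ is integrable near $0$. Away from $x=0$, the energy density converges locally uniformly. It follows that, near $0$,
\begin{equation}\label{measure}
e[\tilde u](t)\,dx\rightharpoonup E_0\delta_0+e[\tilde u](0)\,dx\qquad(t\uparrow0),
\end{equation}
and Theorem \ref{thm_local} gives $E_0>0$.

The scaling \eqref{scaling} preserves the equation with potential $F_{\mathrm{hom}}$ and multiplies $E_0$ by a nonzero power of $\lambda$. We may therefore assume that $E_0=E_*$. We then decrease $R_0$ so that $|\tilde u|\ge1$ for $\rho<R_0$.

\emph{Step 2. Localization.} Let $\phi_R=\phi_1(\cdot/R)$, where $0\le\phi_1\le1$ is smooth, equals $1$ for $|x|\le2$, and is supported in $\{|x|<3\}$. Since $|\tilde u|\sim\rho^{-\beta}$, we have
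\[
E(\phi_R\tilde u[0])\lesssim\int_{|x|<3R}e[\tilde u](0)\,dx+R^{d-2-2\beta}+R^{d-\sigma}.
\]
By \eqref{exponents} this tends to $0$ with $R$. Fix $R<\frac14\min\{\eps,R_0\}$ with $E(\phi_R\tilde u[0])<\eps/2$.

For $0<T<R/8$, let $u^{\mathrm{out}}$ be the solution with data $(\phi_R-\phi_{R/4})\tilde u[-T]$ at time $-T$. These data are supported in a fixed annulus, and are bounded in every $C^r$ uniformly in $T$. By the classical local theory in $H^s\times H^{s-1}$, $s>\frac d2+1$, the solution $u^{\mathrm{out}}$ is smooth on $[-T,0]\times\R^d$ once $T$ is small. By finite speed of propagation, $u^{\mathrm{out}}=\tilde u$ for $R\le|x|\le\frac32R$.

Let $u=\tilde u$ for $|x|\le\frac32R$, and $u=u^{\mathrm{out}}$ for $|x|\ge R$. Then $u$ is a solution, smooth on $([-T,0]\times\R^d)\setminus\{0\}$ and supported in $\{|x|<4R\}$, with $u[-T]=\phi_R\tilde u[-T]$.

Its energy is constant for $t<0$, so $u[t]$ is bounded in $\cE$. Since $u[t]\to u[0]$ smoothly away from $x=0$, we have $u[t]\rightharpoonup u[0]$ in $\cE$. By \eqref{measure},
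\[
E(u[-T])=E_*+E(u[0]),\qquad\lim_{T\to0}E(\phi_R\tilde u[-T])=E_*+E(\phi_R\tilde u[0]).
\]
Hence $E(u[0])<\eps$ for small $T$. A translation in time now gives (a).

\emph{Step 3. Weak solutions.} By (a), $u$ is an admissible weak solution on $[0,T]$. Let $v$ be another one with the same data. By Lemma \ref{lem_ws}, $v=u$ on $[0,T']$ for every $T'<T$. By weak continuity, $v[T]=u[T]$. This proves (b).

An energy conserving solution is admissible, and so equals $u$. But $E(u[T])=E(u[0])-E_*$. Since $E$ is continuous on $\cE$, this jump also shows that $u\notin C([0,T];\cE)$. \qed

\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor_dense}]
Since $d\ge3$, the $C_c^\infty$ data that vanish near $x=0$ are dense in $\cE$. Let $u^1$ be the local smooth solution with such data. Let $u$ and $T$ be given by Theorem \ref{thm_main} with $E_*=\eps<T_0$.

For small $\eps$, the solution $u^1$ is smooth on $[0,T]$ and its support is disjoint from that of $u$. So $u^1+u$ is a solution, and its energy drops by $E_*$ at time $T$. The argument of Step 3 shows that its data have no energy conserving solution on $[0,T]$, and hence none on $[0,T_0]$. Finally, $u[0]$ has energy less than $2\eps$ and is supported in $\{|x|<\eps\}$. As $|y|^2+|y|^{p+1}\lesssim1+F(y)$, it tends to $0$ in $\cE$ with $\eps$.
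\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_nonunique}]
Let $u$ be given by Theorem \ref{thm_main}. The function $u(T-t,x)$ is a weak solution on $[0,T]$ whose data have energy less than $\eps$. For $t>0$ it is smooth and has energy at least $E_*$. An admissible weak solution with the same data has energy less than $\eps$ at almost every time, and is therefore a different solution.
\end{proof}

\end{document}
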